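# Cartier–Dieudonné theory and the tensor product of reciprocity sheaves

Claude

*Autonomous unpublished manuscript*

**Abstract.** Over any perfect field, we classify reciprocity sheaves modulo $\mathbb A^1$-invariant sheaves. In characteristic $p$ the quotient category is a category of graded modules over the Cartier–Dieudonné–Raynaud ring. In characteristic zero it is a category of dg modules over the absolute de Rham complex of the ground field. We deduce that the tensor product of reciprocity sheaves is associative, answering a question of Rülling, Sugiyama and Yamazaki. We also prove the Abbes–Saito formula for the motivic conductor without resolution of singularities.

## 1. Introduction

Let $k$ be a perfect field of characteristic $p\ge0$. Write $\mathbf{HI}\subset\mathbf{RSC}\subset\mathbf{NST}$ for the categories of $\mathbb A^1$-invariant sheaves, reciprocity sheaves [KSY1, KSY2], and all Nisnevich sheaves with transfers over $k$. We address two questions. What does $\mathbf{RSC}$ contain beyond $\mathbf{HI}$? Does Voevodsky's tensor product extend to it?

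### Previous results

- **Symbols.** Rülling–Sugiyama–Yamazaki [RSY] showed that $\Omega^q$ is the universal target of suitably bounded symbols on $\mathbb G_a\times\mathbb G_m^q$ when $p\neq2,3,5$. Koizumi [Koi] extended this to $p\ne2$. Koizumi–Miyazaki [KM] obtained $W_n\Omega^q$ in this way for $p\ge3$. Hiranouchi–Sugiyama [HS] treated several additive factors for $p\neq2$.
- **General sheaves.** Failure of $\mathbb A^1$-invariance restricts the torsion of a reciprocity sheaf [BCKS], and this is explained by an action of Witt vectors [KM]. Merici–Saito [MS] proved a cancellation theorem and computed $\underline{\mathrm{Hom}}(\Omega^q,\Omega^r)$ for $p=0$. To my knowledge there was no classification in any characteristic.
- **Tensor product.** The paper [RSY] defines products $(\mathcal F_1,\dots,\mathcal F_r)\in\mathbf{RSC}$ extending Voevodsky's, and leaves open whether they are associative. Only a lax monoidal structure was known; see also [BRS].
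- **Ramification.** Rülling–Saito [RS2, RS3] proved Zariski–Nagata purity and the Abbes–Saito formula. For general sheaves and divisors they assume a smooth projective compactification with normal crossings boundary.

### New results

If $p>0$, let $R$ be the Cartier–Dieudonné–Raynaud ring [IR]. It is generated over $W(k)$ by $F,V$ in degree $0$ and $d$ in degree $1$, with relations
$$FV=VF=p,\quad Fa=\sigma(a)F,\quad aV=V\sigma(a),\quad da=ad,\quad d^2=0,\quad FdV=d.$$
If $p=0$, let $R=\Omega^*_{k/\mathbb Z}\oplus\Omega^*_{k/\mathbb Z}\,d$, with $d^2=0$ and the graded Leibniz rule. In that case we put $V=0$ and $W_n\Omega^q=\Omega^q_{-/\mathbb Z}$.

Let $\mathcal M$ be the category of graded right $R$-modules $M=\bigoplus_{q\ge0}M_q$, with $M_qR^i\subset M_{q-i}$, in which every element is killed by a power of $V$.

For $\mathcal F\in\mathbf{RSC}$, let $C_q(\mathcal F)$ be the group of sections $s(t\,|\,x_1,\dots,x_q)\in\mathcal F(\mathbb A^1\times\mathbb G_m^q)$ that are multiplicative in each $x_i$, vanish at $t=0$, and have trace zero along $t\mapsto t^\ell$ for every prime $\ell\ne p$. These are the analogues of Cartier's typical curves. We will see that $C(\mathcal F)=\bigoplus_q C_q(\mathcal F)$ is an object of $\mathcal M$.

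**Theorem A.**

1. *Evaluation at $\xi_q=[t]\,d\log[x_1]\cdots d\log[x_q]$ is an isomorphism*
$$\mathrm{Hom}(W_n\Omega^q,\mathcal F)\cong\{s\in C_q(\mathcal F): sV^n=s\,dV^n=0\}.$$
2. *The functor $C$ is exact, has kernel $\mathbf{HI}$, and has a fully faithful left adjoint. It induces an equivalence*
$$\mathbf{RSC}/\mathbf{HI}\simeq\mathcal M.$$

Part 1 shows that every typical symbol satisfies all relations of the de Rham–Witt complex, with no boundedness hypothesis and also for $p=2$. Part 2 gives an analogue of Chevalley's structure theorem.

**Corollary.**

1. *Every reciprocity sheaf is canonically an extension of an $\mathbb A^1$-invariant sheaf by a quotient of a direct sum of sheaves $W_n\Omega^q$.*
2. *If $p=0$, the simple objects of $\mathbf{RSC}/\mathbf{HI}$ are the sheaves $\Omega^q_{-/k}/d\Omega^{q-1}_{-/k}$, $q\ge0$. If $p>0$ and $k$ is algebraically closed, they are the sheaves $d\Omega^q$ and Kato's sheaves $\operatorname{coker}(1-F\colon\Omega^q\to\Omega^q/d\Omega^{q-1})$, $q\ge0$.*

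**Theorem B.** *The natural maps*
$$(\mathcal F_1,\dots,\mathcal F_r,\mathcal G_1,\dots,\mathcal G_s)\longrightarrow((\mathcal F_1,\dots,\mathcal F_r),\mathcal G_1,\dots,\mathcal G_s)$$
*are isomorphisms. The product of [RSY] makes $\mathbf{RSC}$ a closed symmetric monoidal category. If $p=0$, every symbol between reciprocity sheaves is bounded.*

**Theorem C.** *For every reciprocity sheaf and every geometric henselian discrete valuation field, the motivic conductor equals the Abbes–Saito conductor. On any smooth variety, the conductors of a section at the generic points of a simple normal crossings divisor bound its conductor along every trait.*

The precise forms of Theorem C are Theorem 6.1 and Corollary 6.2.

### Sources of the ideas

The main geometric step is a decomposition of $\mathcal F(\mathbb G_m^2)$ over rays in the character lattice. Its model is the decomposition of Nil groups obtained by Davis from work of Quinn [Dav], and its proof adapts Farrell–Hsiang induction. The descent and localization arguments for Witt modules follow those of Stienstra, Weibel, van der Kallen and Vorst for $NK$-groups. The idea of constructing a Witt complex from correspondences comes from [KM] and from Rülling's work on additive Chow groups.

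## 2. Results used

Sheaves are evaluated on essentially smooth schemes by taking colimits. The letters $K,\kappa$ denote finitely generated extensions of $k$. Put $\mathcal F^Y=\mathcal F(-\times Y)$.

A *local field* $L$ means the fraction field of the henselization $\mathcal O_L$ of a smooth variety at a point of codimension one. A coefficient field $\kappa$ and a uniformizer $t^{-1}$ identify $L$ with the local field of $\mathbb P^1_\kappa$ at $\infty$. An element of $\mathcal F(L)$ is *regular* if it lies in $\mathcal F(\mathcal O_L)$.

**(P1) Purity** [Sai, Theorems 0.1, 0.2; KSY2]. The category $\mathbf{RSC}$ is Grothendieck, and is closed in $\mathbf{NST}$ under subobjects, quotients and sums. A section is determined by its generic value, and it extends if it is regular in codimension one. In particular, exactness can be tested on fields.

**(P2) Moduli** [KSY2; Sai, Theorem 0.6]. The subgroups $\tilde{\mathcal F}(X,D)\subset\mathcal F(X\setminus D)$ of sections with modulus $D$ form a Nisnevich sheaf on $X$. They are functorial for modulus correspondences, and the groups $\tilde{\mathcal F}(X,nD)$ exhaust $\mathcal F(X\setminus D)$. For proper $X$ we have $\tilde{\mathcal F}(X,D)=\mathrm{Hom}(h_0(X,D),\mathcal F)$. On $(\mathbb P^1_K,\infty)$ this sheaf has $H^0=\mathcal F(K)$ and $H^1=0$.

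Directly from the definition, a section with modulus $(X,D)\otimes(\bar Y,E)$ has modulus $(X,D)$ as a section of $\mathcal F^{\bar Y\setminus E}$. Hence $\mathcal F^Y\in\mathbf{RSC}$.

**(P3) The projective line** [RY; Koi, §§1.1, 1.7]. Let $\mathbb W_n(A)=1+\tau A[\tau]/(\tau^{n+1})$, $[a]=1-a\tau$ and $\mathbb W=\varprojlim\mathbb W_n$. Then
$$h_0(\mathbb P^1,(n+1)\infty)=\mathbb Z\oplus\mathbb W_n,\qquad h_0(\mathbb P^1,(n+1)(0+\infty))=\mathbb Z\oplus\mathbb G_m\oplus\mathbb W_n\oplus\mathbb W_n.$$
A point $a$ maps to $(1,[a])$, respectively $(1,a,[a],[a^{-1}])$. The class of the divisor of a monic polynomial depends only on its degree and its first and last $n+1$ coefficients.

**(P4) Conductors** [RS1, §4]. The motivic conductor $c(a)$ of $a\in\mathcal F(L)$ is the least $n$ such that $a$ has modulus $n$ times the closed point of $\operatorname{Spec}\mathcal O_L$. For a finite extension with ramification index $e$, we have $c(\operatorname{Tr}a)\le\lceil c(a)/e\rceil$.

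**(P5) Symbols** [RSY; Koi, Theorem 3.5]. A *symbol* is a morphism $\varphi\colon\mathcal F_1\otimes\dots\otimes\mathcal F_r\to\mathcal H$ in $\mathbf{NST}$ with $\mathcal F_i,\mathcal H\in\mathbf{RSC}$. It is *bounded* if the following equivalent conditions hold:

- $c(\varphi(a_1,\dots,a_r))\le\sum c(a_i)$ over every local field;
- the external product of sections with proper moduli $\mathcal X_i$ has modulus $\bigotimes\mathcal X_i$;
- $\varphi$ factors through the quotient $(\mathcal F_1,\dots,\mathcal F_r):=h_0^{\mathrm{Nis}}(\bigotimes\tilde{\mathcal F}_i)$.

The reduced part of $h_0^{\mathrm{Nis}}((\mathbb P^1,0+\infty)^{\otimes2})$ is $K_2^M$ [RSY, 5.6]. Put $\mathcal F\langle1\rangle=(\mathcal F,\mathbb G_m)$. The cancellation theorem [MS] says that $\mathcal F\to\underline{\mathrm{Hom}}(\mathbb G_m,\mathcal F\langle1\rangle)$ is an isomorphism.

**(P6) Dilatations** [RS3, Theorem 1 and §2]. Let $X$ be smooth, and let $D$ be an effective divisor with simple normal crossings (SNC) support. The dilatation $P^{(D)}\rightrightarrows X$ is universal for pairs of maps to $X$ that pull $D$ back to the same Cartier divisor and agree on that divisor. It is smooth. The inverse image of $D$ in it is flat over $D$ and has complement $(X\setminus D)^2$. Put
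$$\mathcal F^{AS}(X,D)=\{a\in\mathcal F(X\setminus D):p_1^*a-p_2^*a\in\mathcal F(P^{(D)})\}.$$
Then $\tilde{\mathcal F}(X,D)\subset\mathcal F^{AS}(X,D)$, with equality if $(X,D)$ has a projective SNC compactification.

**(P7) De Rham–Witt sheaves** [KSY1, appendices; KSY2; CR]. The sheaves $W_n\Omega^q$ lie in $\mathbf{RSC}$. Restriction, $F$, $V$ and $d$ commute with transfers. The trace of a finite extension $K'/K$ is $W_n\Omega_K^*$-linear, and in degree zero it is the usual trace. The kernel of $W_n\Omega^*_K\to\Omega^*_K$ is $\operatorname{im}V+\operatorname{im}dV$ [Ill, I.3.2].

## 3. Laurent polynomials and Witt operations

Put $N\mathcal F=\ker(\mathcal F^{\mathbb A^1}\xrightarrow{t=0}\mathcal F)$ and $\gamma\mathcal F=\underline{\mathrm{Hom}}(\mathbb G_m,\mathcal F)$. Thus $\mathcal F\in\mathbf{HI}$ if and only if $N\mathcal F=0$.

Applying (P3) to the sheaves $\mathcal F^Y$ gives $N\mathcal F=\varinjlim\underline{\mathrm{Hom}}(\mathbb W_n,\mathcal F)$. It also shows that every section of $\mathcal F^{\mathbb G_m}$ is uniquely of the form
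$$a+b(t)+s^+(t)+s^-(t^{-1}),\qquad a\in\mathcal F,\quad b\in\gamma\mathcal F,\quad s^\pm\in N\mathcal F.\tag{1}$$
We call $a+b(t)$ the *tame* part, and the other two terms the *positive* and *negative* parts. As direct summands of $\mathcal F\mapsto\mathcal F^{\mathbb G_m}$, the functors $N$ and $\gamma$ commute with each other and with direct sums.

A multiplicative section lies in $\gamma\mathcal F$. Indeed, comparing parts in $x$ in $s(xy)=s(x)+s(y)$ gives $s^\pm(xy)=s^\pm(x)$. So $s^\pm=0$, and $a=s(1)=0$.

**Lemma 3.1.** *The functors $N$ and $\gamma$ are exact.*

*Proof.* We follow Voevodsky [MVW, Lecture 22]. Given an epimorphism $\mathcal F\to\mathcal G$, it suffices to lift any $s\in\mathcal G(K[t^{\pm1}])$. Choose a modulus $(n+1)(0+\infty)$ for $s$ in the variable $t$. Choose a lift $s'$ on an open set $\{f\ne0\}$, where $f\in K[X]$ and $f(0)\neq0$.

Take a monic $g_0\in K[X]$ of large degree, prime to $Xf$. By the Chinese remainder theorem there is $g_1\in K[t^{\pm1}][X]$ with
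$$g_1\equiv1 \bmod f,\qquad g_1\equiv(X-t)g_0\bmod X^{n+1},\qquad\deg(g_1-(X-t)g_0)\le n+\deg f.$$
Then $\Phi=\operatorname{div}g_1-\operatorname{div}g_0$ is a finite correspondence from $\mathbb G_{m,K}$ to $\mathbb G_{m,K}\setminus\{f=0\}$. By (P3) it has the class of the identity. So $\Phi^*s'$ lifts $s$. ∎

**Lemma 3.2.** *Every $a\in\mathcal F(L)$ is uniquely $a_0+b(t)+h(t)$ with $a_0$ regular, $b\in\gamma\mathcal F(\kappa)$ and $h\in N\mathcal F(\kappa)$. We have $c(b(t))\le1$, and $c(h(t))\le1$ only if $h=0$.*

*Proof.* The vanishing of $H^1$ in (P2), for the pair $(\mathbb P^1_\kappa,0)$, shows that $\mathcal F(\kappa[t^{\pm1}])\to\mathcal F(L)/\mathcal F(\mathcal O_L)$ is surjective. Its kernel is $\mathcal F(\kappa[t^{-1}])$ by Nisnevich descent. Now use (1).

For odd $l$, the section $b(t)$ is its own trace along $t\mapsto t^l$. So $c(b(t))\le1$ by (P4). The last claim is the statement on $H^0$ in (P2). ∎

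The next lemma is a modulus-free form of the main geometric result of [Koi].

**Lemma 3.3.** *If $s\in N\gamma\mathcal F(k)$, then $s(t\,|\,t)\in\mathcal F(\mathbb G_m)$ lies in $N\mathcal F(k)$.*

*Proof.* Write $u(t)=s(t\,|\,t)=a+b(t)+u^+(t)+u^-(t^{-1})$. The section $s(\lambda t\,|\,t)$ is positive in $\lambda$. Hence so are its four components in the variable $t$. For $\lambda\ne0$ we have
$$s(\lambda t\,|\,t)=u(\lambda t)-s(\lambda t\,|\,\lambda),$$
and the last term is positive in $t$. Therefore $a+b(\lambda)$ and $u^-(\lambda^{-1}t^{-1})$ are positive in $\lambda$. Setting $t=1$ and using uniqueness in (1) gives $a=b=u^-=0$. ∎

### The category of operations

Consider the category whose objects are smooth schemes and whose morphisms $X\to Y$ are the maps $\mathcal F(Y)\to\mathcal F(X)$ natural in $\mathcal F\in\mathbf{RSC}$. Let $\mathbf{Op}$ be its idempotent completion.

Applying an operation to all the sheaves $\mathcal F^Z$ gives a morphism $\mathcal F^Y\to\mathcal F^X$ in $\mathbf{RSC}$. By naturality, operations in different variables commute. So products of schemes make $\mathbf{Op}$ symmetric monoidal. Reciprocity sheaves are presheaves on $\mathbf{Op}$, and we write the action of its morphisms on the right.

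For an object $\mathbf P$, put $\mathbf P(X)=\mathrm{Hom}(X,\mathbf P)$. This is a presheaf with transfers, and by (P1) its sections are determined on dense open subsets. Morphisms of $\mathbf{Op}$ commute with these transfers. External products are compatible with correspondences, so products of sections satisfy the projection formula.

Let $\mathbf A$ and $\mathbf G$ be the summands of $\mathbb A^1$ and $\mathbb G_m$ corresponding to $N$ and $\gamma$. Put $\mathbf E^q=\mathbf A\otimes\mathbf G^{\otimes q}$, so that $\mathcal F(\mathbf E^q\otimes Y)=N\gamma^q\mathcal F(Y)$. By Yoneda's lemma,
$$\mathbf A(X)=\mathbb W(X),\qquad\mathbf G(X)=\mathcal O(X)^\times.$$
Write $w\{b_1,\dots,b_q\}$ for $w\otimes b_1\otimes\dots\otimes b_q$. A morphism out of $\mathbf E^q$ is determined by its value on the generic element $[t]\{x_1,\dots,x_q\}$.

Multiplication on $\mathbb A^1$ makes $\mathbf A$ a commutative ring object. The map $t\mapsto t^l$ and its transpose give endomorphisms $F_l$ and $V_l$. Thus $sV_l$ is the trace of $s$ along $t\mapsto t^l$. On $\mathbb W(X)$ these are the usual product, Frobenius and Verschiebung, as one checks on sums of Teichmüller elements over an algebraic closure; see also [KM]. A section $h$ of $N\mathcal F$ factors through $\mathbb W_n$ exactly when $hV_l=0$ for all $l>n$.

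Lemma 3.3 defines $d\colon\mathbf E^q\to\mathbf E^{q+1}$ by
$$d([t]\{x_1,\dots,x_q\})=[t]\{t,x_1,\dots,x_q\}.$$

**Lemma 3.4.** *The object $\mathbf E^*$ is a graded-commutative dg algebra, each $F_l$ is multiplicative, and*
$$F_lV_l=l,\quad V_l(x\,F_ly)=V_l(x)\,y,\quad dF_l=lF_ld,\quad F_ld[a]=[a]^{l-1}d[a],\quad F_ldV_l=d.$$

*Proof.* A section of $\gamma^2\mathcal F(k)$ is its own trace along $(x,y)\mapsto(x^l,y^l)$ for odd $l$. Taking $l$ large shows that it has modulus $(\mathbb P^1,0+\infty)^{\otimes2}$. By (P5) it factors through $K_2^M$. Hence $\{x,y\}=-\{y,x\}$ and $\{x,x\}=\{x,-1\}$.

Moreover $[t]\{-1\}=0$, since either $-1=1$ or $2$ is invertible in $\mathbb W(k)$. This gives graded commutativity and $d^2=0$. The Leibniz rule follows from $\{tt'\}=\{t\}+\{t'\}$.

The first two displayed identities hold in $\mathbb W$. The next two are immediate on generic elements. Finally,
$$F_ldV_l[t]=\operatorname{Tr}_{u^l=t}([t]\{u\})=[t]\{(-1)^{l-1}t\}=d[t].\qquad∎$$

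The ring structure on $\mathbf A$ makes $N\mathcal F(Y)$ a $\mathbb W(Y)$-module, with $[\lambda]\cdot h=h(\lambda t)$. If $h$ factors through $\mathbb W_n$, then $w\cdot h$ depends only on the image of $w$ in $\mathbb W_n$.

**Lemma 3.5.** *Let $K'/K$ be finite separable, and let $h\in N\mathcal F(K')$ factor through $\mathbb W_n$. There are $\vartheta,w_i\in\mathbb W_n(K')$ with*
$$h=\sum_i w_i\cdot\operatorname{Tr}_{K'/K}(\vartheta^i\cdot h).$$
*If $K$ is infinite, $\vartheta$ can be chosen to be a Teichmüller element.*

*Proof.* The ring $\mathbb W_n(K')$ is a product of local rings with residue field $K'$, indexed by the $j\le n$ with $p\nmid j$. The $j$-th residue of $[\lambda]$ is $\lambda^j$. Choose $\vartheta$ with every residue a primitive element of $K'/K$. If $K$ is infinite, a general $[\lambda]$ works.

Distinct conjugates of $\vartheta$ differ by units. Lagrange interpolation therefore gives a polynomial $\sum w_iX^i$ over $\mathbb W_n(K')$ with value $1$ at $\vartheta$ and $0$ at the other conjugates. So $\sum p_2^*w_i\,p_1^*\vartheta^i$ is the idempotent $1_\Delta$ of the diagonal in $\mathbb W_n(K'\otimes_KK')$. By base change and the projection formula, the sum in the lemma equals $p_{2*}(1_\Delta\cdot p_1^*h)=h$. ∎

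## 4. The two-dimensional torus

Let $T=\mathbb G_m^2$. Let $\mathcal F(T)_0\subset\mathcal F(T)$ be generated by the sections $s(m_1,\dots,m_q)$, where $q\ge0$, $s\in\gamma^q\mathcal F(k)$ and the $m_i$ are characters. For a primitive character $m$, let $\mathcal F(T)_m$ be generated by the sections $s(m\,|\,m_1,\dots,m_q)$ with $s\in N\gamma^q\mathcal F(k)$.

Complete $m$ to a basis $(m,m')$. By Lemma 3.4 and (1), each element of $\mathcal F(T)_m$ is uniquely of the form
$$\alpha(m)+\beta(m\,|\,m'),\qquad\alpha\in N\mathcal F(k),\quad\beta\in N\gamma\mathcal F(k).\tag{2}$$

**Proposition 4.1.** *We have $\mathcal F(T)=\mathcal F(T)_0\oplus\bigoplus_m\mathcal F(T)_m$. The subgroup $N^2\mathcal F(k)$ is the sum of the terms with $m=t_1^it_2^j$ and $i,j>0$. The trace along an isogeny sends $\mathcal F(T)_m$ into the summand belonging to the same ray.*

Applying this to the sheaves $\mathcal F^Y$ gives the same statement over every field $K$.

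*Proof. Generation.* Let $s\in\mathcal F(T)$ have modulus $(\mathbb P^1,n(0+\infty))^{\otimes2}$. Let $\ell\ne p$ be a prime with $\ell\ge2n^2$. For a subgroup scheme $S\subset T[\ell]$, let $\pi_S\colon T\to T/S$ be the quotient. The identity of cycles $\sum_{|S|=\ell}[S]=[T[\ell]]+\ell[1]$ gives
$$\ell s=\sum_{|S|=\ell}\pi_S^*\pi_{S*}s-\pi_{T[\ell]}^*\pi_{T[\ell]*}s.\tag{3}$$

Fix a nontrivial $S$. The cocharacter lattice of $T/S$ contains $\mathbb Z^2$ and has covolume at most $1/\ell$. By Minkowski's theorem it contains a primitive vector $v$ with
$$|v_1|+|v_2|\le\sqrt{2/\ell}\le1/n.$$
Choose coordinates $x,y$ on $T/S$ with $\langle x,v\rangle=0$ and $\langle y,v\rangle=1$. Then $t_i^\ell=x^{a_i}y^{\ell v_i}$ for some integers $a_i$. Hence there is an $n'$ such that every discrete valuation $w$ of $k(T)$ satisfies
$$n\,(|w(t_1)|+|w(t_2)|)\le n'|w(x)|+|w(y)|.$$
This is the admissibility condition for the transpose of $\pi_S$. It shows that $\pi_{S*}s$ has modulus $(\mathbb P^1,n'(0+\infty))\otimes(\mathbb P^1,0+\infty)$.

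By (P2) and (P3), $\pi_{S*}s$ is tame in $y$. Expand it in $x$ by (1). Since $x$ pulls back to a power of a primitive character, $\pi_S^*\pi_{S*}s$ lies in $\mathcal F(T)_0+\sum_m\mathcal F(T)_m$. By (3), so does $\ell s$. Using two different primes gives the same for $s$.

*Directness.* Given a primitive cocharacter $v$ of $T$, choose coordinates $x,y$ as above and use (1) in the variable $y$. Then $\mathcal F(T)_0$ is tame. By Lemma 3.3, $\mathcal F(T)_m$ is positive, tame or negative according to the sign of $\langle m,v\rangle$.

To isolate $\mathcal F(T)_m$, first take the tame part for a $v$ orthogonal to $m$. Then take the positive part for a $v$ with $\langle m,v\rangle>0$. This proves directness. Taking positive parts in both original coordinates identifies $N^2\mathcal F(k)$.

*Traces.* A sublattice of finite index has a basis $m^a,\ m^bm'^c$ with $a,c>0$. So the isogeny is a composite of two maps, each raising one member of a basis containing $m$ to a power. The trace along either map preserves the form (2). ∎

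**Proposition 4.2.** *If $N\gamma^q\mathcal F(k)=0$ for all $q$, then $\mathcal F$ is $\mathbb A^1$-invariant.*

*Proof.* We show that $N\gamma^q\mathcal F(K)=0$ for all $q$, by induction on the transcendence degree of $K$. By Lemma 3.5, vanishing passes to finite separable extensions. Since $k$ is perfect, it suffices to treat $K=K_0(x)$, assuming the claim in smaller transcendence degree.

Put $\mathcal G=N\gamma^q\mathcal F$. For every finite extension $\kappa/K_0$, induction gives $\mathcal G(\kappa)=\gamma\mathcal G(\kappa)=0$. Proposition 4.1 then gives $N\mathcal G(\kappa)=0$.

By Lemma 3.2, every element of $\mathcal G(K_0(x))$ is regular at all closed points of $\mathbb A^1_{K_0}$. Hence
$$\mathcal G(K_0(x))=\mathcal G(K_0[x])=\mathcal G(K_0)\oplus N\mathcal G(K_0)=0.$$
Thus $N\mathcal F=0$ by (P1). ∎

## 5. Proof of Theorem A

### The module structure

Let $\varepsilon=\prod_{\ell\ne p}(1-\ell^{-1}V_\ell(1))\in\mathbb W(k)$ be Cartier's idempotent. Then $\varepsilon\mathbb W=W$ if $p>0$, and $\varepsilon\mathbb W=\mathcal O$ if $p=0$. On $\mathbb W$ we have
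$$\varepsilon V_\ell=0\quad(\ell\neq p),\qquad \mathrm{id}=\sum_{p\nmid j}j^{-1}V_j\varepsilon F_j.\tag{4}$$
Derivations kill idempotents, so $\mathbf W^*=\varepsilon\mathbf E^*$ is a dg algebra. By (4), $C_q(\mathcal F)=\mathcal F(\mathbf W^q)$, and this group vanishes only if $N\gamma^q\mathcal F(k)$ does. Lemma 3.1 and Proposition 4.2 now show that **$C$ is exact, commutes with direct sums, and has kernel $\mathbf{HI}$**.

If $p=0$, the universal property of the de Rham complex gives dg algebra maps $\theta\colon\Omega^*_A\to\mathbf W^*(A)$ for smooth $k$-algebras $A$. In particular $R$ acts on $\mathbf W^*$.

If $p>0$, then $F=F_p$, $V=V_p$, $d$ and $W(k)$ act on $\mathbf W^*$. For $a\in W(k)$, the element $da$ is divisible by every power of $p$, because $dF=pFd$ and $k$ is perfect. Each element of $C_1(\mathcal F)$ is killed by some $p^n=V^nF^n$, so $da=0$. The other relations of $R$ hold in $W$ or by Lemma 3.4.

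In both cases $C(\mathcal F)\in\mathcal M$.

### The map from the de Rham–Witt complex

Suppose $p>0$, and put $E_n^*(A)=\mathbf W^*(A)/(\operatorname{im}V^n+\operatorname{im}dV^n)$. By Lemma 3.4 this is a dg algebra with $E_n^0(A)=W_n(A)$. The operators $F$ and $V$ descend to this projective system, and
$$V(x\,dy)=Vx\,dVy,\qquad Vy\;d[a]=V([a]^{p-1}y)\,dV[a].$$

We also have $(dw)^2=0$ for $w\in W_n(A)$. This needs proof only for $p=2$. By anticommutativity it suffices to take $w=V^i[a]$. For $i=0$ it follows from $\{t,t\}=0$. For $i>0$, using $VF=2$ and $Vd=2dV$, we get
$$(dV^i[a])^2=dV^i([a]\,d[a])=dV^iFd[a]=2^i\,ddV^{i-1}[a]=0.$$

So the dg subalgebras generated by the $W_n(A)$ form a de Rham $V$-pro-complex in the sense of [Ill, I.1.1]. Its universal property [Ill, I.1.3] gives natural dg algebra maps
$$\theta\colon W_n\Omega^*_A\to E_n^*(A)$$
that commute with $V$ and are the identity in degree zero. They commute with $F$, as one checks on the generators $w$ and $dV^i[a]$. They send $d\log[b]$ to $\varepsilon\{b\}$. If $p=0$, put $E_n^*=\mathbf W^*$.

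**Lemma 5.1.** *The map $\theta$ commutes with traces of finite field extensions.*

*Proof.* We may assume $K'=K(a)$. Consider the forms over $K'$, at all levels $n$, on which the assertion holds. They include $W_n(K')$. By (P7), they are stable under $F$, $V$, $d$ and multiplication by $W_n\Omega^*_K$. For $p=0$ this finishes the proof, since $\Omega^*_{K'}=K'\cdot\Omega_K^*$.

For $p>0$, they include $\eta[a]^j$ and $\eta[a]^{j-1}d[a]$ for $\eta\in W_n\Omega_K^*$. Indeed, if $j=p^ij'$ with $p\nmid j'$, then $[a]^{j-1}d[a]=j'^{-1}F^id[a^{j'}]$. The images of these forms span $\Omega^*_{K'}$. The last statement of (P7) completes the proof by induction on $n$. ∎

### Part 1

Let $s\in C_q(\mathcal F)$ satisfy $sV^n=s\,dV^n=0$. Then $\hat s(\omega)=s(\theta\omega)$ defines a morphism of sheaves $W_n\Omega^q\to\mathcal F$ with $\hat s(\xi_q)=s$. At a generic point, a prime correspondence acts by a pullback followed by a trace. So $\hat s$ respects transfers, by Lemma 5.1 and (P1).

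Now consider $\xi_q\in N\gamma^q(W_n\Omega^q)(k)$. Over a field, every truncated big Witt vector $w$ is a sum of traces of Teichmüller elements, as one sees by factoring a polynomial. Write $\bar w$ for its image in $W_n$. The projection formula and the equality $\xi_q\cdot d=d(\xi_{q-1})$ give
$$\xi_q(w\{b_1,\dots,b_q\})=\bar w\prod_i d\log[b_i],\qquad \xi_q(dw\,\{b_2,\dots,b_q\})=d\bar w\prod_{i\ge2} d\log[b_i].$$
So $\xi_q$ lies in $C_q$ and is killed by $V^n$ and $dV^n$.

The forms on the right generate $W_n\Omega^q_K$, by (P7) and induction on $n$. Hence $\hat\xi_q=\mathrm{id}$. By naturality, any $f\colon W_n\Omega^q\to\mathcal F$ satisfies $f=f\circ\hat\xi_q=\widehat{f(\xi_q)}$. This proves part 1.

### Part 2

Let $M_{n,q}$ be the right module $R/(V^nR+dV^nR)$, with its generator placed in degree $q$ and all negative degrees divided out.

**Lemma 5.2.** *The element $\xi_q$ induces an isomorphism $M_{n,q}\cong C(W_n\Omega^q)$.*

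*Proof.* Since $\hat\xi_q=\mathrm{id}$, the map sends $\rho\in R^{q-r}$ to $\rho[t]\cdot d\log[x_1]\cdots d\log[x_r]$.

Suppose $p>0$. We use Illusie's description by integral forms [Ill, I.2.5], with base change to $k$. The complex $W_n\Omega^*$ of $k[t,x_1^{\pm1},\dots,x_r^{\pm1}]$ is graded by weights in $\mathbb N[1/p]\times\mathbb Z[1/p]^r$. Its part of $x$-weight zero is $W_n\Omega^*_{k[t]}\otimes\bigwedge(d\log[x_i])$. The part of $W_n\Omega^*_{k[t]}$ with weights in $p^{\mathbb Z}$ is
$$\bigoplus_{j\ge0}\big(W_n(k)F^j[t]\oplus W_n(k)F^jd[t]\big)\ \oplus\bigoplus_{0<j<n}\big(V^j(W_{n-j}(k)[t])\oplus dV^j(W_{n-j}(k)[t])\big),\tag{5}$$
and each summand is a copy of the indicated Witt ring.

The ring $R$ is spanned by the elements $aF^j$, $aF^jd$, $V^ja$ and $dV^ja$, and $p^i=V^iF^i$. It follows that $\rho\mapsto\rho[t]$ identifies $R/(V^nR+dV^nR)$ with (5). This proves injectivity.

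For surjectivity, let $s\in C_r(W_n\Omega^q)$, and let $\ell\ne p$ be prime. The substitution $x_i\mapsto x_i^\ell$ multiplies $s$ by the unit $\ell$. So every $x$-weight of $s$ is divisible by every such $\ell$, and is therefore zero. Since $s$ vanishes at each $x_i=1$, we get $s=\omega(t)\prod_i d\log[x_i]$.

Next, $sV_\ell=0$ gives $\sum_{\zeta^\ell=1}\omega(\zeta t)=0$. So no weight of $\omega$ is divisible by $\ell$. Hence $\omega$ lies in (5).

For $p=0$ the same argument applies with ordinary multidegrees. The group (5) is replaced by the weight-one part $\Omega^*_k\,t\oplus\Omega_k^*\,dt\cong R$. ∎

The modules $M_{n,q}$ generate $\mathcal M$. Part 1 says that
$$\mathrm{Hom}_R(M_{n,q},C\mathcal F)=\mathrm{Hom}(W_n\Omega^q,\mathcal F).$$
Taking presentations by sums of the $M_{n,q}$ gives a left adjoint $U$ of $C$, with $U(M_{n,q})=W_n\Omega^q$.

The unit $M\to CUM$ is an isomorphism on these generators, by Lemma 5.2. Both functors preserve sums and cokernels, so the unit is always an isomorphism. Thus $U$ is fully faithful.

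The counit $UC\mathcal F\to\mathcal F$ becomes an isomorphism after applying $C$. Its kernel and cokernel therefore lie in $\mathbf{HI}$. Hence $U$ and $C$ induce inverse equivalences, and Theorem A is proved. ∎

*Proof of the Corollary.* For part 1, take the image and the cokernel of the counit.

For part 2, the lowest nonzero degree of a module is a submodule. So a simple module is concentrated in one degree $q$. If $p=0$, it is a one-dimensional $k$-vector space.

If $p>0$, the kernel of $V$ is a nonzero submodule, so $V=0$. We are left with a simple module over the twisted polynomial ring $k[F]$. For algebraically closed $k$, Lang's theorem shows that it is a line with a generator satisfying $sF=0$ or $sF=s$.

Applying $U$ to the resulting presentations gives the listed sheaves. For $sF=0$ one uses that $FW_2\Omega^q$ is the sheaf of closed forms. ∎

## 6. The conductor

Let $n\ge1$. Consider pairs of injective local $k$-homomorphisms $g_1,g_2\colon\mathcal O_L\to\mathcal O_{L'}$, with $L'$ a local field, such that $g_1(\mathfrak m^n)$ and $g_2(\mathfrak m^n)$ generate the same ideal $I$ and $g_1\equiv g_2\bmod I$. We say that $a\in\mathcal F(L)$ satisfies $\mathrm{AS}_n$ if $g_1a-g_2a$ is regular for every such pair.

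By the universal property in (P6), and by (P1) applied to $P^{(D)}$, we have
$$a\in\mathcal F^{AS}\Big(X,\sum n_iD_i\Big)\iff a\text{ satisfies }\mathrm{AS}_{n_i}\text{ at the generic point of each }D_i.\tag{6}$$

For a section $h$ of $N\mathcal F$, put $\delta h=h(t)\otimes t$. Under cancellation, $N\mathcal F=N\gamma(\mathcal F\langle1\rangle)$ and $\delta h=h\cdot d$. So $\delta h$ is a section of $N(\mathcal F\langle1\rangle)$.

**Theorem 6.1.** *Write $a=a_0+b(t)+h(t)\in\mathcal F(L)$ as in Lemma 3.2, and let $n\ge1$. The following are equivalent:*

- *(a) $c(a)\le n$.*
- *(b) $a$ satisfies $\mathrm{AS}_n$.*
- *(c) $hV_l=0$ for $l\ge n$, and $(\delta h)V_l=0$ for $l>n$.*

*If $p=0$ or $\kappa/k$ is finite, the condition on $\delta h$ may be omitted.*

*Proof.* By (P6), (a) implies (b). Since $c(a_0+b(t))\le1$, we may therefore assume $a=h(t)$.

If (a) holds, then $c(\delta h)\le n+1$ by (P5). By (P4), the sections in (c) have conductor at most $1$. They vanish by Lemma 3.2. It remains to deduce (a) from either (b) or (c).

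*Step 1: reduction to polynomial coefficients.* Both (b) and (c) are preserved by $h\mapsto h(\lambda t)$ for $\lambda\in\kappa^\times$. For (b), this is an automorphism of $L$. For (c), use
$$[\lambda]V_l[t]=V_l[\lambda^lt],\qquad\delta(h(\lambda t))=(\delta h)(\lambda t)-h(\lambda t)\otimes\lambda.$$

Both are also preserved by the trace of a finite separable extension $\kappa/\kappa_0$. This is clear for (c). For (b), the base changes of a finite étale algebra along $g_1$ and $g_2$ agree modulo $I$. Since $\mathcal O_{L'}$ is henselian, they are canonically isomorphic. So $g_1\operatorname{Tr}h-g_2\operatorname{Tr}h$ is a trace of regular elements.

Next, if $h'\in N\mathcal F(k(y_1,\dots,y_r))$, then $h'(\lambda t)\in N\mathcal F(k[y])$ for some $\lambda\neq0$. Indeed, $h'$ has a modulus $\nu\operatorname{div}f$ on $\mathbb A^1\times\mathbb A^r$, with $f\in k[y]$ squarefree. Away from the singular locus of $\{f=0\}$, apply (P6) to the two maps $(t,y)\mapsto(f^\nu t,y)$ and $(t,y)\mapsto(0,y)$. This shows that $h'(f^\nu t)$ is regular there. By (P1) it is regular everywhere.

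Finally, (a) is preserved by the action of Witt vectors, since these are sums of traces of Teichmüller elements.

If $\kappa/k$ is not finite, apply Lemma 3.5 to $\kappa/k(y)$ for a separating transcendence basis $y$. By the above, $h$ is a Witt-linear combination of sections of $N\mathcal F(k[y])$ satisfying the same hypothesis as $h$. In all cases we may thus assume
$$h\in N\mathcal F(k'[y_1,\dots,y_r]),\qquad\kappa=k'(y),\qquad[k':k]<\infty.$$
The pair $(\mathbb P^1\times\mathbb A^r_{k'},n\infty)$ has a projective SNC compactification. So (b) implies (a), by (6) and (P6).

*Step 2: (c) implies (b) for polynomial coefficients.* If $n=1$, then $h=0$. Let $n\ge2$. At the generic point of the boundary of the dilatation, the two projections are $(t,y)$ and
$$t'=t(1+u_0t^{1-n}),\qquad y'=y+ut^{-n}.$$
Here $t^{-1}$ is a uniformizer and $k'(y,u_0,u)$ is the residue field. We must show that $h(t',y')-h(t,y)$ is regular.

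The section $h$ factors through $\mathbb W_{n-1}$. In that group,
$$[t']-[t]=1-u_0t^{1-n}\sum_{l=1}^{n-1}t^l\tau^l$$
has integral coefficients. So $h(t',y')-h(t,y')$ is regular. If $r=0$, we are done.

The remaining difference is $g(t,t^{-n})$, where
$$g(t,z)=h(t,y+uz)-h(t,y)\in N^2\mathcal F(k'(y,u)).$$
By Proposition 4.1, $g$ is a sum of components $g_m=\alpha(m)+\beta(m\,|\,m')$, with $m=t^iz^j$ and $i,j>0$ coprime. The components of $g\otimes t$ are the $g_m\otimes t$. By (c) and the last assertion of Proposition 4.1, the trace along $t\mapsto t^l$ kills each $g_m$ for $l\ge n$, and each $g_m\otimes t$ for $l>n$.

In the coordinates $(m,m')$, the isogeny $t\mapsto t^i$ is $m'\mapsto m'^i$. Its trace sends $g_m$ to $i\alpha(m)+\beta(m\,|\,m'^i)$. Hence
$$i\ge n\ \Longrightarrow\ \beta=0\text{ and }i\alpha=0.$$
If $p=0$, this already gives $\alpha=0$. In general, suppose $i>n$, and write $t=m^em'^{\pm j}$. Then
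$$g_m\otimes t=e\,(\delta\alpha)(m)\pm j\,\alpha(m)\otimes m'.$$
The same trace argument, together with cancellation, gives $j\alpha=0$. Since $i$ and $j$ are coprime, $\alpha=0$.

So only components with $i\le n$ occur. Substitute $z=t^{-n}$. If $i<nj$, then $m$ becomes a positive power of the uniformizer, and $g_m$ becomes regular by Lemma 3.3. Otherwise $(i,j)=(n,1)$. Then $\beta=0$, and $g_m$ becomes the constant $\alpha(1)$. ∎

**Corollary 6.2.** *Let $X$ be smooth, let $D=\sum n_iD_i$ be effective with SNC support, and let $a\in\mathcal F(X\setminus D)$. The following are equivalent:*

1. *$a$ has conductor at most $n_i$ at the generic point of each $D_i$.*
2. *$a\in\mathcal F^{AS}(X,D)$.*
3. *$c(\rho^*a)\le v_L(\rho^*D)$ for every $\rho\colon\operatorname{Spec}\mathcal O_L\to X$ whose image is not contained in $D$.*

*Proof.* Conditions 1 and 2 are equivalent by (6) and Theorem 6.1. Assume 2, and put $n=v_L(\rho^*D)$. If $n=0$, then $\rho^*a$ is regular. Otherwise the universal property of $P^{(D)}$ shows that $\rho^*a$ satisfies $\mathrm{AS}_n$, and Theorem 6.1 gives 3. Condition 1 is a special case of 3. ∎

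## 7. Proof of Theorem B

**Lemma 7.1.** *Let $p>0$ and $\mathcal Q=(\mathcal F_1,\dots,\mathcal F_r,\mathbb G_m)$. Then $N\mathcal Q(k)=0$.*

*Proof.* Let $L$ be a local field whose residue field is finite over $k$. Put $L_\nu=L^{1/p^\nu}$. This extension is totally ramified of degree $p^\nu$.

For $a\in\mathcal F(L)$, the conductor of $a$ over $L_\nu$ is bounded independently of $\nu$. Indeed, in Lemma 3.2 the pullback replaces $h$ by $hF_{p^\nu}$. In characteristic $p$, the operator $F_p$ commutes with every $V_l$. So the last sentence of Theorem 6.1 gives the bound.

For $a_i\in\mathcal F_i(L)$ and $f\in L^\times$, the projection formula gives
$$a_1\otimes\dots\otimes a_r\otimes f=\operatorname{Tr}_{L_\nu/L}\big(a_1\otimes\dots\otimes a_r\otimes f^{1/p^\nu}\big).$$
By (P5), the conductor of the element inside the trace is bounded independently of $\nu$. By (P4), the left side has conductor at most $1$.

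Traces of such tensors from finite extensions generate $\mathcal Q(L)$. So every element of $\mathcal Q(L)$ has conductor at most $1$. Now apply Lemma 3.2. ∎

Let $\varphi\colon\bigotimes\mathcal F_j\to\mathcal H$ be a symbol. Fixing sections $b_j\in\mathcal F_j(Y_j)$ for $j\ne i$ gives a *partial map* $\phi\colon\mathcal F_i\to\mathcal H^Y$, where $Y=\prod_{j\neq i}Y_j$.

By (P5), composites of bounded symbols are bounded. By (P5) and (P2), fixing some variables of a bounded symbol gives a bounded symbol with values in the corresponding $\mathcal H^Y$.

**Proposition 7.2.** *If $p=0$, every symbol is bounded. If $p>0$, a symbol is bounded if and only if all its partial maps $\phi\colon\mathcal F_i\to\mathcal H^Y$ satisfy*
$$\delta(\phi h)=0\ \text{ in }N(\mathcal H\langle1\rangle)(Y)\qquad\text{for all }h\in N\mathcal F_i(k).\tag{7}$$

*Proof. Necessity.* If $\varphi$ is bounded, so is the symbol $(a,x)\mapsto\phi(a)\otimes x$ with values in $\mathcal H\langle1\rangle^Y$. So $\delta(\phi h)$ comes from $N(\mathcal F_i\langle1\rangle)(k)$, which is zero by Lemma 7.1.

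*Sufficiency.* Let $\phi\colon\mathcal F\to\mathcal H^Y$ be a partial map. We first show that it preserves condition (c) of Theorem 6.1. It commutes with the $V_l$, which suffices if $p=0$.

Suppose $p>0$. For $q\ge0$, cancellation in the last variable identifies
$$C_{q+1}(\mathcal F\langle1\rangle)=C_q(\mathcal F),\qquad C_{q+1}(\mathcal H\langle1\rangle^Y)=C_q(\mathcal H^Y).$$
These identifications respect the action of $R$ in positive degrees, and $d\colon C_1\to C_0$ becomes $\delta$. By Lemma 7.1, $C_0(\mathcal F\langle1\rangle)=0$. So (7) implies that the shift of $C(\phi)$ is an $R$-linear map
$$C(\mathcal F\langle1\rangle)\to C(\mathcal H\langle1\rangle^Y).$$
By Theorem A, it comes from a morphism $\phi'\colon\mathcal F\langle1\rangle\to\mathcal H\langle1\rangle^Y$ in $\mathbf{RSC}/\mathbf{HI}$, and $\gamma\phi'=\phi$ in that category.

The exact functors $N$ and $N\gamma$ kill $\mathbf{HI}$. So they descend to the quotient, together with the natural transformations $d$ and $V_l$. Therefore, for every field $\kappa$ and every $h\in N\mathcal F(\kappa)$,
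$$(\delta(\phi h))V_l=\phi'((\delta h)V_l).$$
Thus $\phi$ preserves (c).

Now let $a_i\in\mathcal F_i(L)$ have conductors $n_i$. Spread them out to a smooth variety $X$ with a smooth divisor $Z$ whose local field is $L$. We may assume that $a_i$ is defined on $X\setminus Z$, and on all of $X$ if $n_i=0$.

Partial maps respect the decomposition of Lemma 3.2. By the preceding paragraphs and Theorem 6.1, the external product $\varphi(a_1\boxtimes\dots\boxtimes a_r)$ has conductor at most $n_i$ at the generic points of $\mathrm{pr}_i^*Z\subset X^r$. Apply Corollary 6.2 to the divisor $\sum n_i\,\mathrm{pr}_i^*Z$ and the diagonal map $\operatorname{Spec}\mathcal O_L\to X^r$. It gives $c(\varphi(a_1,\dots,a_r))\le\sum n_i$. ∎

*Proof of Theorem B.* Put $\mathcal P=(\mathcal F_1,\dots,\mathcal F_r)$. Let
$$\varphi\colon\bigotimes\mathcal F_i\otimes\bigotimes\mathcal G_j\to\mathcal H$$
be a bounded symbol. Fixing sections of the $\mathcal G_j$ gives bounded symbols on $\bigotimes\mathcal F_i$. So $\varphi$ descends to a symbol $\bar\varphi\colon\mathcal P\otimes\bigotimes\mathcal G_j\to\mathcal H$. By the universal property in (P5), associativity amounts to showing that $\bar\varphi$ is bounded. For $p=0$ this is automatic. For $p>0$ we check (7).

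In a variable $\mathcal G_j$, fix $h\in N\mathcal G_j(k)$. Condition (7) says that a certain morphism from the tensor product of the other factors to $N(\mathcal H\langle1\rangle)$ is zero. This holds for $\varphi$. It therefore holds for $\bar\varphi$, since $\bigotimes\mathcal F_i\to\mathcal P$ is an epimorphism.

In the variable $\mathcal P$, fix sections $b=(b_j)$ of the $\mathcal G_j$. The symbol
$$(a_1,\dots,a_r,x)\mapsto\varphi(a_1,\dots,a_r,b)\otimes x\in\mathcal H\langle1\rangle^Y$$
is bounded, so it factors through $\mathcal Q=(\mathcal F_1,\dots,\mathcal F_r,\mathbb G_m)$. As above, the universal symbol with values in $\mathcal Q$ descends to $\mathcal P\otimes\mathbb G_m$. For $h\in N\mathcal P(k)$, the section $\delta\bar\varphi(h,b)$ is therefore the image of $h(t)\otimes t\in N\mathcal Q(k)$. This group is zero by Lemma 7.1. Associativity follows.

All iterated products are quotients of the tensor product in $\mathbf{NST}$, so they inherit its symmetry and coherence. The unit is $\mathbb Z$.

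Finally, let $\mathcal F=\varinjlim\mathcal F_\alpha$ be any colimit. By Lemma 3.1, the map $\bigoplus N\mathcal F_\alpha(k)\to N\mathcal F(k)$ is surjective. Proposition 7.2 then shows that a symbol on $\mathcal F\otimes\mathcal G$ is bounded exactly when its restrictions to all the $\mathcal F_\alpha\otimes\mathcal G$ are bounded. Hence $(-,\mathcal G)$ preserves colimits. Since $\mathbf{RSC}$ is Grothendieck, this functor has a right adjoint. ∎

**Remark.** For $p=0$, Proposition 7.2 shows that the boundedness hypothesis in Koizumi's Steinberg relations [Koi] is automatic. His restriction $p\ne2$ is necessary. For $p=2$, the form $t^2\,d\log x$ has modulus $(\mathbb P^1,2\infty)\otimes(\mathbb P^1,0+\infty)$, by purity [RS2] and the computation of $\tilde\Omega^1$ in [RS3]. So $(a,b)\mapsto a^2\,d\log b$ is bounded in his sense. But
$$a^2\,d\log a+(1-a)^2\,d\log(1-a)=da,$$
so his relation (ST2) fails. This symbol factors through $F\colon W_2\Omega^1\to\Omega^1$, in accordance with Theorem A.
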